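\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\db}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}

\title{\bf Flat Bloch Bands in Smooth Isotropic Elastic Media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A periodic isotropic elastic medium with an exactly flat Bloch band is constructed in the plane. Its Lam\'e moduli and density are infinitely differentiable, its density is positive, and its elastic energy is positive definite. The medium has no defect, yet it supports time harmonic vibrations of finite energy. Absolute continuity of the spectrum, which is known for scalar waves in the plane and for elastic waves when the shear modulus is constant, therefore fails for isotropic elasticity. The flat band comes from a first order system of positive index whose solutions generate solutions of the Lam\'e system. An open and dense condition on the moduli is also found that excludes flat bands for every density.
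\end{abstract}

\section{Introduction}

Periodic elastic crystals are used both to stop waves and to slow them down, and these effects are strongest at high contrast. Ammari, Kang and Lee \cite{AKL} describe the high contrast band structure in two dimensions. Lipton and Perera \cite{LP} expand the Bloch eigenvalues of three dimensional crystals in convergent series in the inverse contrast, and they note that a pass band can shrink to one point in the limit. The same collapse occurs for scalar waves \cite{HL}. A band consisting of one point transports no energy. It is an eigenvalue of the infinite crystal, and its eigenfunctions vibrate in place forever. Can this happen in an ordinary elastic crystal, with no passage to a limit? This is the problem of absolute continuity for periodic elasticity, see \cite{Sus,BS2}.

We consider time harmonic waves in the plane, governed by
\begin{equation}\label{lame}
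-\nabla\cdot\big(\lambda(\nabla\cdot u)I+2\mu\,\mathcal E(u)\big)=\omega^2\rho u,\qquad x\in\mathbb R^2,
\end{equation}
where $\mathcal E(u)$ is the symmetric gradient. By a \emph{smooth crystal} we mean a triple of real $\mathbb Z^2$ periodic $C^\infty$ functions $\lambda,\mu,\rho$ with
\begin{equation}\label{pos}
\mu>0,\qquad \kappa:=\lambda+\mu>0,\qquad \rho>0 .
\end{equation}
The first two inequalities say that the elasticity tensor is positive definite. A Bloch wave with quasi-momentum $\alpha\in Y^*=(-\pi,\pi]^2$ is a nonzero solution of \eqref{lame} with $u(x+n)=e^{i\alpha\cdot n}u(x)$ for $n\in\mathbb Z^2$. The crystal has a \emph{flat band} at $\omega^2$ if a Bloch wave of frequency $\omega$ exists for every $\alpha$.

In this article we construct a smooth crystal with a flat band, see Theorem \ref{main}. The problem of absolute continuity thus has a negative answer for isotropic elasticity in the plane. We also identify a first order operator, depending on the moduli only, which must degenerate whenever a flat band is present. As a result there is an open dense set of moduli for which no choice of density produces a flat band, see Theorem \ref{ac}.

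The approach starts from the Kolosov--Muskhelishvili formula \cite{Mus}, which expresses static displacements of a homogeneous body through holomorphic potentials. We find equations on the medium under which a formula of this kind, with one potential, holds at a positive frequency. The potential then solves a generalized Cauchy--Riemann equation in the sense of Vekua \cite{Vek}. In each period cell we place a radially graded inclusion across which the potential is forced to wind once. The winding gives the Cauchy--Riemann problem a positive index. Since the index does not depend on $\alpha$, a Bloch wave exists for every quasi-momentum. Most of the work lies in solving the equations for the medium exactly while keeping it smooth and respecting \eqref{pos}.

Earlier work on absolute continuity goes back to Thomas \cite{Tho}, who treated Schr\"odinger operators using complex quasi-momenta. For scalar second order operators with smooth periodic coefficients in the plane the spectrum is always absolutely continuous \cite{Mor,BS1,SS}. Friedlander \cite{Fri} proves this in all dimensions under a reflection symmetry, and Fu and Huang \cite{FH} exclude flat bands for generic scalar coefficients. Surveys are given in \cite{Sus,Ku2}. For isotropic elasticity Birman and Suslina \cite{BS2} prove absolute continuity when $\mu$ is constant. To our knowledge the case of a general smooth shear modulus has remained open. Filonov \cite{Fil} obtains a flat band for a scalar operator with H\"older coefficients, in dimension at least three, from a compactly supported eigenfunction. That route is closed here, since the Lam\'e system with smooth moduli has the unique continuation property \cite{DR}.

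Our mechanism is closer to the one behind Landau levels \cite{DN} and the chiral model of twisted bilayer graphene \cite{TKV,BEWZ}, where flat bands come from holomorphic line bundles. The step from the potential to the displacement is modeled on the Laplace transformations with which Novikov and Veselov \cite{NV} construct flat excited levels in a magnetic field. The elastic problem has no magnetic field, and the inclusion supplies the nonzero degree. We note the limits of the result. It does not decide the question in three dimensions or for piecewise constant two phase crystals. Also $\lambda$ is negative in part of our crystal, as \eqref{pos} permits.

The next section fixes the spectral setting and writes \eqref{lame} as a first order system. The main theorems are stated in section \ref{sec-main}, and the representation by a potential is given in section \ref{sec-rep}. The matrix and the inclusion are constructed in sections \ref{sec-matrix} and \ref{sec-incl} and are joined in section \ref{sec-glue}. Sections \ref{sec-index} and \ref{sec-ac} contain the proofs of the main theorems. An estimate for periodic potentials is proved in the appendix.

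\section{Hilbert space setting and first order form of the Lam\'e system}

Let $A$ be the self-adjoint operator in $L^2(\mathbb R^2,\rho\,dx)^2$ associated with the form $\int\lambda|\nabla\cdot u|^2+2\mu|\mathcal E(u)|^2$ on $H^1(\mathbb R^2)^2$. It is the direct integral of the operators $A^\alpha$, $\alpha\in Y^*$, which act on $\alpha$ quasi-periodic fields and have compact resolvent. After conjugation by $e^{i\alpha\cdot x}$ they form an analytic family in $\alpha\in\mathbb C^2$. We use two standard consequences, see \cite{FS} and \cite[Chapter 4]{Ku1}. First, $A$ has no singular continuous spectrum. Second, if $\omega^2$ is an eigenvalue of $A$, then \eqref{lame} has a nonzero $\alpha$ quasi-periodic solution for every $\alpha\in\mathbb C^2$.

Write $z=x_1+ix_2$, $\partial=\frac12(\partial_1-i\partial_2)$, $\db=\frac12(\partial_1+i\partial_2)$, and set
\begin{equation}\label{coef}
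\beta=\frac{\kappa}{2(\kappa+\mu)},\qquad G=\db\log\mu,\qquad R=\frac{\omega^2\rho}{4\mu}-\partial\db\log\mu .
\end{equation}
Thus $\kappa=2\beta\mu/(1-2\beta)$, and for $\mu>0$ the condition $\kappa>0$ is the same as $0<\beta<\frac12$.

\begin{lemma}\label{first}
Let $u$ be a smooth real vector field on an open set, and put $U=u_1+iu_2$ and $v=\mu^{1/2}\bar U$. Then $u$ solves \eqref{lame} if and only if there is a function $w$ with
\begin{equation}\label{sys}
\db v=-\tfrac12Gv+\bar w-\Pi,\qquad \db w=\tfrac12Gw-G\Pi-R\bar v,\qquad \Pi=2\beta\re(w-Gv).
\end{equation}
In that case $w=\mu^{-1/2}\big(\kappa\re\partial U+\partial(\mu U)\big)$.
\end{lemma}

\begin{proof}
The energy density is $4\kappa(\re\partial U)^2+4\mu|\db U|^2$, so \eqref{lame} reads
\begin{equation}\label{clame}
\db(\kappa\re\partial U)+\partial(\mu\db U)+\tfrac14\omega^2\rho U=0 .
\end{equation}
The first equation in \eqref{sys} says that $w=\Pi+\mu^{-1/2}\partial(\mu U)$. This gives $\re(w-Gv)=\Pi+\mu^{1/2}\re\partial U$, so the third equation becomes $\Pi=\mu^{-1/2}\kappa\re\partial U$. With these substitutions the second equation, multiplied by $\mu^{1/2}$, is
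\[
\db(\kappa\re\partial U)+\mu\db\big(\mu^{-1}\partial(\mu U)\big)+\mu RU=0 .
\]
The middle term equals $\partial(\mu\db U)+\mu U\partial\db\log\mu$, and we obtain \eqref{clame}.
\end{proof}

With $\Psi=(v,w)$ the system \eqref{sys} has the form $\mathcal D\Psi=B\bar\Psi$, where $B$ is a smooth matrix function and
\begin{equation}\label{D}
\mathcal D\begin{pmatrix}v\\ w\end{pmatrix}=
\begin{pmatrix}\db v+\frac12Gv+\beta(w-Gv)\\[2pt] \db w-\frac12Gw+\beta G(w-Gv)\end{pmatrix}.
\end{equation}
The frequency and the density enter only through $B$.

\section{Flat bands and absolute continuity}\label{sec-main}

\begin{theorem}[Existence of a flat band]\label{main}
For every $\omega>0$ there is a smooth crystal with the following properties.
\begin{enumerate}
\item For every $\alpha\in Y^*$, equation \eqref{lame} has at least two linearly independent $\alpha$ quasi-periodic solutions.
\item The number $\omega^2$ is an eigenvalue of $A$, with infinitely many linearly independent eigenfunctions in the Schwartz class.
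\item The moduli $\lambda$ and $\mu$ are constant outside finitely many disks in each period cell. The total area of these disks can be made as small as desired.
\end{enumerate}
\end{theorem}

Call the moduli $(\lambda,\mu)$ \emph{regular} if $\mathcal D+k$ is invertible, from periodic $H^1$ fields to periodic $L^2$ fields, for at least one $k\in\mathbb C$.

\begin{theorem}[Criterion for absolute continuity]\label{ac}
If the moduli of a smooth crystal are regular, then the spectrum of $A$ is purely absolutely continuous, whatever the density. Among smooth periodic moduli with $\mu,\kappa>0$, the regular ones are open in the $C^1$ topology and dense in the $C^\infty$ topology. They include all moduli with constant $\mu$.
\end{theorem}

Theorem \ref{main} is proved in section \ref{sec-index} and Theorem \ref{ac} in section \ref{sec-ac}. In sections \ref{sec-rep} to \ref{sec-index} we take $\omega=1$ and use a large period $L$. A change of scale at the end restores the unit cell.

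\section{Representation of displacements by a single potential}\label{sec-rep}

Let $\mu>0$, $P>0$ and $\beta$ be real functions, and let $t$ and $b$ be complex functions. With $G=\db\log\mu$ we abbreviate
\begin{equation}\label{abbr}
a=\tfrac12G+\beta(t-G),\qquad j=t-\beta(t-G),\qquad C=\db\log P-2a .
\end{equation}

\begin{definition}
Smooth functions $(\mu,\beta,t,P,b)$ on an open set form a \emph{compatible set} if $\mu>0$, $P>0$, $0<\beta<\frac12$ and
\begin{align}
\db t&=Gt+\beta(t-G)^2,\label{c1}\\
\partial b+\bar Cb+\db\bar j-C\bar j&=\beta P,\label{c2}\\
\re\partial C+|b|^2-|j|^2&=-(1-\beta)P.\label{c3}
\end{align}
The medium of a compatible set has shear modulus $\mu$ and
\begin{equation}\label{medium}
\kappa=\frac{2\beta\mu}{1-2\beta},\qquad \rho=4\mu\big(P-|t|^2+\beta|t-G|^2+\partial\db\log\mu\big).
\end{equation}
\end{definition}

Positivity of $\rho$ is not part of the definition and has to be checked separately.

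\begin{lemma}\label{rep}
Given a compatible set, let $f$ be a smooth solution of
\begin{equation}\label{CR}
(\db+a)f=b\bar f .
\end{equation}
Then the following pair solves \eqref{sys} for the medium \eqref{medium} with $\omega=1$:
\begin{equation}\label{vw}
v=\partial f+(\bar C+\bar a)f+\bar j\bar f,\qquad w=tv-P\bar f .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{medium} we have $P=R+|t|^2-\beta|t-G|^2$. Substitute $w=tv+y$ in \eqref{sys}. By \eqref{c1} the term in $v$ drops out of the equation for $y$, and the system becomes
\begin{equation}\label{vy}
(\db+a)v=\bar j\bar v+(1-\beta)\bar y-\beta y,\qquad (\db-a)y=-P\bar v-j\bar y .
\end{equation}
Take $y=-P\bar f$. Since $\db\log P-a=C+a$, the second equation is the complex conjugate of the formula for $v$. For the first equation we use $\partial\bar f=\bar bf-\bar a\bar f$ and $\db(\bar C+\bar a)-\partial a=\re\partial C$ to compute
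\begin{align*}
(\db+a)(\partial+\bar C+\bar a)f&=(\partial b+\bar Cb)\bar f+(|b|^2+\re\partial C)f,\\
(\db+a)(\bar j\bar f)&=(\db\bar j-C\bar j)\bar f-|j|^2f+\bar j\bar v .
\end{align*}
By \eqref{c2} and \eqref{c3} the sum is $\bar j\bar v+\beta P\bar f-(1-\beta)Pf$, as required.
\end{proof}

\begin{remark}\label{kolosov}
For constant $\mu$ and $\beta$ the functions $t=-1/(\beta\bar z)$, $P=(1-\beta)|t|^2$, $b=0$ give a compatible set with $\rho=0$. The solutions of \eqref{CR} are $f=-\beta\bar zF$ with $F$ holomorphic, and \eqref{vw} becomes Kolosov's formula $\bar v=(1-\beta)F-\beta z\overline{F'}$. The medium is smooth at the origin although $t$ is not. The factor $\bar z$ in $f$ is the source of the winding.
\end{remark}

We will need the radial form of the equations. Put $\sigma=\log|z|^2$, let a prime denote $d/d\sigma$ from now on, and take
\[
G=\frac{\gamma}{\bar z},\qquad t=\frac{\tau}{\bar z},\qquad b+j=\frac{s}{\bar z},\qquad C=\frac{c}{\bar z},\qquad P=\frac{p}{|z|^2},
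\]
where $\beta$, $\gamma=(\log\mu)'$ and the \emph{state} $(\tau,s,c,p)$ are real functions of $\sigma$. Then $j=\ell/\bar z$ with $\ell=\tau-\beta(\tau-\gamma)$. Equations \eqref{c1}--\eqref{c3} and the definition of $C$ become
\begin{equation}\label{ode}
\begin{aligned}
\tau'&=(1+\gamma)\tau+\beta(\tau-\gamma)^2, &\qquad s'&=c(2\ell-s)+\beta p,\\
c'&=s(2\ell-s)-(1-\beta)p, & p'&=\big(c+1+\gamma+2\beta(\tau-\gamma)\big)p .
\end{aligned}
\end{equation}
The density is positive exactly when
\begin{equation}\label{rhopos}
\varrho:=\frac{|z|^2\rho}{4\mu}=p-\tau^2+\beta(\tau-\gamma)^2+\gamma'>0 .
\end{equation}
We regard $\beta$ and $\gamma$ as controls in \eqref{ode}. This system remains meaningful for $\beta=0$ and $\beta=\frac12$ and for discontinuous controls. It preserves the sign of $p$.

\section{Construction of the matrix}\label{sec-matrix}

Let $\mathbb T_L=\mathbb C/L(\mathbb Z+i\mathbb Z)$, $L\ge4$, identified with the square of side $L$ centered at $0$. Let $\mathbb T_\infty=\mathbb C$ and $\langle z\rangle=1+|z|$. The letter $M$ denotes constants independent of $L$. Fix smooth radial functions $\varphi_0,\varphi_1\ge0$, where $\varphi_0$ is supported in $|z|<1$ and has integral one, while $\varphi_1$ vanishes near $0$ and equals one for $|z|\ge1$. Let $\mathcal G_L$ be the Green's function of $\partial\db$ on $\mathbb T_L$, with $\mathcal G_\infty=\frac2\pi\log|z|$. Define
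\[
\mathcal K_LF=V-V(0),\qquad V=\mathcal G_L*\Big(F-\varphi_0\int F\Big).
\]
Then $\partial\db\mathcal K_LF=F$ for $|z|\ge1$. The following estimate is proved in the appendix.

\begin{lemma}\label{pot}
If $|F|\le\langle z\rangle^{-4}$, then $|\mathcal K_LF|+\langle z\rangle^2|\nabla\mathcal K_LF|\le M$ for $4\le L\le\infty$.
\end{lemma}

Fix an even integer $N\ge2$. Let $\wp$ be the Weierstrass function of $\mathbb Z+i\mathbb Z$, and let $e_0$ be a real regular value of $\wp^{N/2}$. Put
\[
E=L^{-N}\big(\wp(z/L)^{N/2}-e_0\big)\quad(L<\infty),\qquad E=z^{-N}\quad(L=\infty).
\]
Then $|E|\le M|z|^{-N}$, and $E\to z^{-N}$ locally uniformly away from $0$ as $L\to\infty$. For finite $L$ the function $E$ has $N$ simple zeros $z_1,\dots,z_N$. Their distances from each other and from $0$ are proportional to $L$. We seek $P$ and $b$ in the form
\begin{equation}\label{ansatz}
P=\delta|E|^2e^{\phi},\qquad b=e^{-\phi}q\,\bar E/E .
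\end{equation}
A function $F$ is called symmetric if $F(\bar z)=\overline{F(z)}$.

\begin{theorem}\label{matrix}
For each even $N\ge2$ there is $\delta>0$ for which the following hold.
\begin{enumerate}
\item For every constant $\beta\in[0,\frac12]$, the system \eqref{ode} with $\gamma=0$ has a solution $\mathbf X_\beta=(0,s,c,p)$ on $\sigma\ge0$, with $p>0$, that depends continuously on $\beta$. For $\beta=0$ it satisfies
\begin{equation}\label{orbit}
s=0,\qquad (c+1)^2+2p=(N-1)^2 .
\end{equation}
\item For every constant $\beta\in(0,\frac12)$ and all large $L<\infty$ there is a symmetric compatible set of the form \eqref{ansatz} on $\{z\in\mathbb T_L:|z|>1\}\setminus\{z_1,\dots,z_N\}$. The functions $\mu,t,\phi,q,j/E$ and $\rho$ are smooth across the $z_i$, and $\rho>0$ on all of $|z|>1$. Outside the unit disks about the $z_i$ we have $\mu=1$ and $t=0$.
\item As $L\to\infty$ these sets converge, with all derivatives on compact subsets of $\{z\in\mathbb C:|z|>1\}$, to the radial compatible set with state $\mathbf X_\beta$.
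\end{enumerate}
\end{theorem}

\begin{proof}
If $\mu=1$ and $t=0$ everywhere, then $\rho=4P$ vanishes at the $z_i$. To prevent this we first modify $\mu$ and $t$ near these points. Fix a real smooth function $\psi(\zeta)$ that vanishes for $\zeta\ge1$ and has $\psi_\zeta(0)=1$. For finite $L$ and small $\eta>0$ set, on $\zeta=|z-z_i|^2\le1$,
\[
\log\mu=\eta\psi(\zeta),\qquad t=(z-z_i)\Theta(\zeta),\qquad
\Theta_\zeta=\eta\psi_\zeta\Theta+\beta(\Theta-\eta\psi_\zeta)^2,\quad\Theta(1)=0 .
\]
Elsewhere, and everywhere if $L=\infty$, set $\mu=1$ and $t=0$. Then \eqref{c1} holds and $\Theta=O(\eta^2)$. The functions $a$ and $\iota=\overline{j/E}$ are smooth, are supported in these disks, and are $O(\eta)$ in $C^1$ for fixed $L$.

Substitution of \eqref{ansatz} shows that on $|z|\ge1$ equations \eqref{c2} and \eqref{c3} read $\partial q=F_1$ and $-\partial\db\phi=F_2$, where
\begin{align*}
F_1&=\delta\beta\varphi_1E^2e^{2\phi}+\Big[2\bar aq-Ee^\phi\big(\db\iota-(\db\phi-2a)\iota\big)\Big],\\
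F_2&=\delta(1-\beta)\varphi_1|E|^2e^\phi+e^{-2\phi}|q|^2-\Big[|j|^2+2\re\partial a\Big].
\end{align*}
It therefore suffices to find a fixed point of the map
\begin{equation}\label{fix}
(\phi,q)\longmapsto(-\mathcal K_LF_2,\ \db\mathcal K_LF_1).
\end{equation}
We work with real $\phi\in C^1(\mathbb T_L)$ and complex $q\in C(\mathbb T_L)$, normed by $\sup\big(|\phi|+\langle z\rangle^2|\nabla\phi|+\langle z\rangle^2|q|\big)$. Take $\eta=\eta(L)$ so small that, on the unit ball, the bracketed terms have size and Lipschitz constant at most $1/L$ in the norm $\sup\langle z\rangle^4|\cdot|$. By Lemma \ref{pot}, on the ball of radius $r\le1$ the map \eqref{fix} has size at most $M(\delta+r^2+1/L)$ and Lipschitz constant at most $M(\delta+r+1/L)$. Choose $r$ small and then $\delta$ small. The map is then a contraction of this ball, uniformly for $\beta\in[0,\frac12]$ and large $L\le\infty$.

The fixed point is continuous in $\beta$ and is smooth by elliptic regularity. It is symmetric by uniqueness, because $E$, $\mu$ and $t$ are symmetric. Outside the unit disks about the $z_i$ we have $\rho=4P>0$. Inside them, \eqref{medium} and $|\phi|\le1$ give
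\[
\rho/(4\mu)\ge m_L\zeta+\eta(1-M\zeta)-M\eta^4,
\]
with $m_L>0$ independent of $\eta$. This is positive if $\eta(L)$ is small enough. Property 2 follows.

On a fixed compact subset of $\mathbb C$ the bracketed terms vanish for large $L$, and interior estimates bound all derivatives of $(\phi,q)$ uniformly. Since $\nabla\mathcal G_L\to\nabla\mathcal G_\infty$, dominated convergence with the kernel bound \eqref{green} shows that every limit point is a fixed point for $L=\infty$ in the same ball. By uniqueness the whole family converges to that fixed point.

For $L=\infty$ the map \eqref{fix} commutes with the substitutions $(\phi,q)\mapsto\big(\phi(e^{i\theta}z),e^{i(2N-1)\theta}q(e^{i\theta}z)\big)$. Hence $\phi$ and $\bar zb$ are radial, and $\bar zb$ is real by symmetry. This defines $\mathbf X_\beta$ and proves property 3. If $\beta=0$, then $q=0$, so that $s=0$, $c'=-p$ and $p'=(c+1)p$. Thus $(c+1)^2+2p$ is constant. The bounds on $\phi$ give $p\to0$ and $c\to-N$ as $\sigma\to\infty$, and \eqref{orbit} follows.
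\end{proof}

\section{Construction of the radial inclusion}\label{sec-incl}

We now connect a singularity of the kind in Remark \ref{kolosov} to the radial limit of the matrix.

\begin{theorem}\label{incl}
There are an even integer $N$, a number $\sigma_+>0$, a number $\epsilon\in(0,\frac12)$ and a radial compatible set on $\mathbb C\setminus\{0\}$ with the following properties.
\begin{enumerate}
\item Its medium extends smoothly to $\mathbb C$ and satisfies \eqref{pos} there.
\item Near the origin $\gamma=0$, the state and $\beta$ are analytic functions of $|z|^2$, and
\begin{equation}\label{origin}
\beta\tau=-1+O(|z|^2),\qquad c=1+O(|z|^2),\qquad s-\ell=O(|z|^4).
\end{equation}
\item For $\sigma\ge\sigma_+$ we have $\mu=1$, $\beta=\epsilon$, and the state is $\mathbf X_\epsilon$. Moreover $-1/\epsilon<c-s<0$ on $[\sigma_+,\sigma_++3]$.
\end{enumerate}
\end{theorem}

The first lemma gives the solution near the center.

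\begin{lemma}\label{center}
Let $0<\beta_0<\frac12$, $\varkappa>0$ and $\zeta=\varkappa e^\sigma$. There are analytic functions $\beta,\tau,s,c,p$ of $\zeta$ near $\zeta=0$, independent of $\varkappa$, that solve \eqref{ode} with $\gamma=0$ and $\varrho=\zeta$. They satisfy \eqref{origin}, and at $\zeta=0$
\[
\beta=\beta_0,\qquad(\tau,s,c,p)=\Big(-\frac1{\beta_0},\ -\frac{1-\beta_0}{\beta_0},\ 1,\ \frac{1-\beta_0}{\beta_0^2}\Big).
\]
\end{lemma}

\begin{proof}
Introduce unknowns $h,n,d$ by $\tau=-1/h$, $p=n/h^2$, $s=d-n/h$, and put $\beta=1-n+\zeta h^2$. Then $\varrho=\zeta$ and $s-\ell=d-\zeta h$. The prime is $\zeta\,d/d\zeta$, and \eqref{ode} becomes
\[
h'=\beta-h,\quad n'=(c-1)n,\quad c'=-(d-\zeta h)^2-(1-\beta)\zeta,\quad d'=c(2\zeta h-d).
\]
The right sides vanish at $\zeta=0$, $(h,n,c,d)=(\beta_0,1-\beta_0,1,0)$. Their Jacobian with respect to $(h,n,c,d)$ at this point is triangular, with diagonal $(-1,0,0,-1)$. The Briot--Bouquet theorem \cite[Chapter 4]{IKSY} states that an analytic system $\zeta\,dY/d\zeta=F(\zeta,Y)$ with $F(0,Y_0)=0$ has a unique analytic solution with $Y(0)=Y_0$, provided no eigenvalue of $F_Y(0,Y_0)$ is a positive integer. It applies here. The last equation gives $d=\beta_0\zeta+O(\zeta^2)$, so $s-\ell=O(\zeta^2)$. The other relations in \eqref{origin} follow from the values at $\zeta=0$.
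\end{proof}

As $\beta_0\to\frac12$ the state at the center tends to $\mathbf Y_*=(-2,-1,1,2)$. For $\Gamma\ge2$ let $\mathbf Y_\Gamma$ be the solution of \eqref{ode} with $\beta=\frac12$, $\gamma=\Gamma$ and $\mathbf Y_\Gamma(0)=\mathbf Y_*$. The relation $s=-c$ is preserved along it, and
\begin{equation}\label{stageA}
\tau'=\tfrac12\big((1+\tau)^2+\Gamma^2-1\big),\qquad c'=-(\tau+\Gamma+c)c-\tfrac12p,\qquad p'=(c+1+\tau)p .
\end{equation}
The first equation decouples. Its solution increases from $-2$ and reaches $0$ at
\[
T(\Gamma)=\int_{-1}^1\frac{2\,dy}{y^2+\Gamma^2-1}\le\frac4{\Gamma^2-1}.
\]

\begin{lemma}\label{shoot}
There are $\Gamma_*>2$ and $p_*>0$ such that $\mathbf Y_{\Gamma_*}(T(\Gamma_*))=(0,0,0,p_*)$, and the component $s$ of $\mathbf Y_\Gamma(T(\Gamma))$ changes sign at $\Gamma=\Gamma_*$.
\end{lemma}

\begin{proof}
As long as $\sigma\le T(\Gamma)$ and $c\ge0$, the function $c$ decreases and $p\le2e^{2\sigma}$. So the solution exists until $c$ vanishes or $T(\Gamma)$ is reached. At every zero of $c$ we have $c'<0$. Hence the set $\mathcal U$ of $\Gamma\ge2$ for which $c$ has a zero in $(0,T(\Gamma))$ is open in $[2,\infty)$. While $c\ge0$ we have $c'\ge-(\Gamma+1+e^{2T})$. Therefore $\mathcal U$ is bounded and $c(T(\Gamma))\to1$ as $\Gamma\to\infty$.

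We check that $2\in\mathcal U$. Since $\tau''=(1+\tau)\tau'$, the ratio $p/\tau'$ does not decrease while $c\ge0$. For $\Gamma=2$ it starts at $1$, so $p\ge\tau'\ge\frac32$ and $c'\le-c^2-\frac34$. Thus $c$ vanishes no later than
\[
\tfrac2{\sqrt3}\arctan\tfrac2{\sqrt3}<\tfrac2{\sqrt3}\cdot\tfrac\pi3=T(2).
\]
Let $\Gamma_*=\sup\mathcal U$. Then $\Gamma_*>2$ and $\Gamma_*\notin\mathcal U$. The function $c(T(\Gamma))$ is defined and analytic on a neighborhood of $[\Gamma_*,\infty)$. It is nonnegative and not identically zero on this half line, and it is negative at points of $\mathcal U$ near $\Gamma_*$. So it changes sign at $\Gamma_*$, and the same holds for $s=-c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{incl}]
We first make the connection using the extreme values of $\beta$, and then show that it survives smoothing of the controls.

\emph{Step 1: a limiting trajectory.} When $\beta=0$ the relations $\tau=s=0$ are preserved, and \eqref{ode} and \eqref{rhopos} reduce to
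\begin{equation}\label{stageB}
c'=-p,\qquad p'=(c+1+\gamma)p,\qquad p+\gamma'>0 .
\end{equation}
Choose an even $N$ so large that the equation
\[
(K-1)^2+K+2p_*=(N-1)^2
\]
has a root $K>\Gamma_*+2$. Start at a time $\sigma_0$ from $c=0$, $p=p_*$ with the control $\gamma=(1-1/K)\max(K+c,0)$. For $-K\le c\le0$ we have $dp/dc=-(c+1+\gamma)$. Thus $p$ is a concave function of $c$, equal to $p_*$ at $c=0$ and to $p_*+K/2$ at $c=-K$. It follows that $c$ reaches $-K$ at a finite time $\sigma_1$, and $\gamma'=-(1-1/K)p$ before that time.

For $\sigma\ge\sigma_1$ we have $\gamma=0$, and by the choice of $K$ the solution lies on the curve \eqref{orbit}. The part of this curve with $p>0$ is a single orbit. We can therefore choose $\sigma_0$, and then $\sigma_+>\max(0,\sigma_1)+1$, so that the solution equals $\mathbf X_0$ for $\sigma\ge\sigma_+$. Denote its third component by $c_0(\sigma)$.

\emph{Step 2: a four parameter family.} Let $\vartheta$ be smooth, equal to one near $\sigma_0$, and zero near $[\sigma_1,\infty)$. For $\nu=(\nu_1,\nu_2,\nu_3,\Gamma)$ near $(0,0,0,\Gamma_*)$ define, on $\sigma\ge\sigma_0$,
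\[
c_\nu=c_0+\big(\nu_1-\nu_2(\sigma-\sigma_0)\big)\vartheta,\qquad p_\nu=-c_\nu',\qquad\gamma_\nu=p_\nu'/p_\nu-c_\nu-1 .
\]
These functions solve the two equations in \eqref{stageB}. They agree with the trajectory of Step 1 for $\sigma\ge\sigma_1$, and $(c_\nu,p_\nu)(\sigma_0)=(\nu_1,p_*+\nu_2)$. Fix $r>0$ so small that for $|\nu_1|,|\nu_2|\le r$ we have $p_\nu>0$ and the Lipschitz function $\gamma_\nu$ satisfies
\begin{equation}\label{margin}
\gamma_\nu(\sigma_0)>\Gamma_*+\tfrac12,\qquad\gamma_\nu'\ge-\Big(1-\frac1{2K}\Big)p_\nu .
\end{equation}
Put $\sigma_-=\sigma_0-T(\Gamma)-\nu_3$. Extend $\gamma_\nu$ by $\Gamma$ on $[\sigma_-,\sigma_0)$ and by $0$ on $(-\infty,\sigma_-)$. Take $\beta=\frac12$ before $\sigma_0$ and $\beta=0$ after it. Solve \eqref{ode} forward from $\mathbf Y_*$ at $\sigma_-$ and backward from $\mathbf X_0(\sigma_+)$ at $\sigma_+$. The two solutions differ at $\sigma_0$ by
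\[
\Phi(\nu)=\mathbf Y_\Gamma(T(\Gamma)+\nu_3)-(0,0,\nu_1,p_*+\nu_2).
\]
Consider the box $\mathcal B$ given by $|\nu_1|,|\nu_2|\le r$, $|\Gamma-\Gamma_*|\le r_1$, $|\nu_3|\le r_2$. Choose $r_1<\frac12$ small and then $r_2$ small. By Lemma \ref{shoot}, the components $\tau,s,c,p$ of $\Phi$ have strictly opposite signs on the pairs of faces where $\nu_3,\Gamma,\nu_1,\nu_2$, respectively, are extreme. We also arrange that $\Gamma>2$ on $\mathcal B$ and that $\tau\le\frac12$ along the forward solutions.

\emph{Step 3: smoothing.} For small $\epsilon>0$ apply Lemma \ref{center} with $\beta_0=\frac12-\epsilon$. Take $\varkappa$ so small that this solution is defined for $\sigma\le\sigma_0+1$, and that there it and its control $\beta_c(\sigma)$ stay within $\epsilon/2$ of their values at $\zeta=0$. Choose a smooth control $\beta$ with values in $(0,\frac12)$ that equals $\beta_c$ for $\sigma\le\sigma_0$ and equals $\epsilon$ for $\sigma\ge\sigma_0+\epsilon$. Let $\gamma$ be the convolution of $\gamma_\nu$ with a nonnegative mollifier supported in $[0,\epsilon_1]$, where $\epsilon_1\le\epsilon$ is chosen below. It vanishes for $\sigma\le\sigma_-$ and for $\sigma\ge\sigma_1+\epsilon_1$.

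With these controls, continue the solution of Lemma \ref{center} forward from $\sigma_-$, and continue $\mathbf X_\epsilon$ backward from $\sigma_+$. As $\epsilon\to0$ the data converge to those of Step 2, and the controls remain bounded and converge locally in $L^1$, uniformly on $\mathcal B$. By Gronwall's inequality both solutions exist up to $\sigma_0$ and converge uniformly to those of Step 2. Their difference at $\sigma_0$ is continuous in $\nu$, and for small $\epsilon$ it has the same signs as $\Phi$ on the faces of $\mathcal B$. By the Poincar\'e--Miranda theorem it vanishes at some $\nu\in\mathcal B$. This gives a smooth solution of \eqref{ode} on $\mathbb R$ with $p>0$.

\emph{Step 4: positivity of the density.} We check \eqref{rhopos} on five intervals, uniformly for $\nu\in\mathcal B$.
\begin{itemize}
\item For $\sigma\le\sigma_-$ we have $\varrho=\varkappa e^\sigma>0$.
\item On $[\sigma_-,\sigma_-+\epsilon_1]$ we have $\gamma,\gamma'\ge0$ and $\tau<0$, so $\varrho\ge p-(1-\beta)\tau^2$. The right side equals $\varkappa e^{\sigma_-}$ at $\sigma_-$, and its derivative is bounded independently of $\epsilon_1$. It stays positive if $\epsilon_1$ is small compared with $\varkappa$, and we choose $\epsilon_1$ in this way.
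\item On $[\sigma_-+\epsilon_1,\sigma_0]$ we have $\gamma=\Gamma$. Here $\varrho$ is uniformly close to the value of $p-\tau^2+\frac12(\Gamma-\tau)^2$ along $\mathbf Y_\Gamma$. This value is at least $\frac78$, because $-2\le\tau\le\frac12$ and $\Gamma\ge2$.
\item On $[\sigma_0,\sigma_+]$ we have $\tau\to0$ and $p\to p_\nu$ as $\epsilon\to0$. The jump of $\gamma_\nu$ at $\sigma_0$ is upward, so \eqref{margin} gives $\varrho\ge p_\nu/(2K)-o(1)>0$.
\item For $\sigma\ge\sigma_+$ we have $\varrho=p>0$.
\end{itemize}

Define $\mu$ by $(\log\mu)'=\gamma$ and $\mu(\sigma_+)=1$. Near the origin $\mu$ and $\rho=4\mu\varkappa$ are positive constants, and $\beta$ is analytic in $|z|^2$ with value $\beta_0$ at $0$. This proves properties 1 and 2. On $[\sigma_+,\sigma_++3]$ the function $c-s$ tends uniformly to $c_0\in[-N,-K]$ as $\epsilon\to0$. Property 3 therefore holds for small $\epsilon$.
\end{proof}

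\section{Exact matching of the inclusion and the matrix}\label{sec-glue}

Fix $N$, $\sigma_+$ and $\epsilon$ as in Theorem \ref{incl}, and take the matrix of Theorem \ref{matrix} with $\beta=\epsilon$. On the annulus $\mathcal A=\{\sigma_+\le\sigma\le\sigma_++3\}$ the matrix tends to the inclusion as $L\to\infty$, but the two need not coincide. Since $\beta$ is free to vary, the compatibility equations are underdetermined, and we can remove the mismatch by a correction supported where $\sigma$ lies in $J=[\sigma_++1,\sigma_++2]$. Compactly supported corrections for an underdetermined equation are used in a similar way by Corvino \cite{Cor}.

\begin{theorem}\label{glue}
For large $L$ there is a compatible set on $\mathcal A$, with $\mu=1$, $t=0$ and $\rho>0$, that equals the inclusion for $\sigma\le\sigma_++1$ and equals the matrix for $\sigma\ge\sigma_++2$.
\end{theorem}

\begin{proof}
\emph{Step 1: reduction to one equation.} When $\mu=1$ and $t=0$, equation \eqref{c1} is trivial, $\rho=4P$, and \eqref{c2} and \eqref{c3} read
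\begin{equation}\label{flat}
\partial(Pb)=\beta P^2,\qquad\partial\db\log P+|b|^2+(1-\beta)P=0 .
\end{equation}
The first equation shows that $Pb$, viewed as a vector field, is curl free. For the inclusion and for the matrix this field is symmetric, so its circulation around $\mathcal A$ is zero. Hence $Pb=\db\chi$ for a real function $\chi$ on $\mathcal A$, and $\beta=P^{-2}\partial\db\chi$. Put $\xi=P-\chi$, $y=\log P$ and $\theta=\arg z$. After multiplication by $|z|^2P$ the second equation in \eqref{flat} becomes
\begin{equation}\label{F}
\mathcal F(\xi,y):=\xi''+\tfrac14\xi_{\theta\theta}+e^{\sigma+2y}+e^{-y}\big(\xi'^2+\tfrac14\xi_\theta^2\big)-2\big(y'\xi'+\tfrac14y_\theta\xi_\theta\big)=0 .
\end{equation}
Conversely, every smooth real solution of \eqref{F} defines $P,b,\beta$ satisfying \eqref{flat}. Let $Z_\infty=(\xi_\infty,y_\infty)$ and $Z_L$ be the solutions of \eqref{F} given by the inclusion and by the matrix. We fix the additive constants in $\chi$ so that $Z_L\to Z_\infty$ in $C^\infty(\mathcal A)$.

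\emph{Step 2: the linearized equation.} Write $X=c-s$ for the inclusion. Then $\xi_\infty'=e^{y_\infty}X$, $y_\infty'=c$, and \eqref{ode} gives $X'=sX-p$. The derivative of $\mathcal F$ at $Z_\infty$ is
\[
\mathcal L(f,g)=f''-2sf'+\tfrac14f_{\theta\theta}+e^{y_\infty}\big((2p-X^2)g-2Xg'\big).
\]
Let $m>0$ solve $m'=-\frac12(c+3s)m$. Direct differentiation using \eqref{ode} gives
\begin{gather}
m\,\mathcal L(f,g)=m\big(f''-2sf'+\tfrac14f_{\theta\theta}\big)-\big(2mXe^{y_\infty}g\big)',\label{div}\\
m''+2(sm)'=\tfrac14Qm,\qquad Q:=c^2-s^2+2p,\qquad Q'=2p(1+\epsilon X).\label{Q}
\end{gather}
By property 3 of Theorem \ref{incl}, we have $X\ne0$ and $Q'>0$ on $\mathcal A$.

We solve $\mathcal L(f_ke^{ik\theta},g_ke^{ik\theta})=h_ke^{ik\theta}$ for a continuous function $h_k(\sigma)$ supported in $J$. If $k^2>1+2\max|Q|$, divide $J$ into $|k|$ equal intervals $J_i$. On each of them take a translated and dilated copy $\vartheta_i\in C_c^\infty(J_i)$ of one fixed nonnegative bump function. For each of the finitely many remaining values of $|k|$, use the single interval $J$ and a real $\vartheta_1\in C_c^\infty(J)$ with $\int m(Q-k^2)\vartheta_1\ne0$. This is possible because $Q$ is not constant. In both cases set
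\[
f_k=\sum_i\frac{4\int_{J_i}mh_k}{\int m(Q-k^2)\vartheta_i}\,\vartheta_i,\qquad
g_k=\frac{-1}{2mXe^{y_\infty}}\int_{\sigma_+}^\sigma m\Big(h_k-f_k''+2sf_k'+\frac{k^2}4f_k\Big).
\]
The equation holds by \eqref{div}. By \eqref{Q} the last integrand has integral zero over each $J_i$. Therefore $g_k$ is supported in $J$, and in the maximum norm
\begin{equation}\label{modes}
\|f_k^{(n)}\|\le M_n(1+|k|)^{n-2}\|h_k\|\quad(n\ge0),\qquad(1+|k|)\|g_k\|+\|g_k'\|\le M\|h_k\| .
\end{equation}

Let $W$ be the Banach algebra of real functions $h=\sum h_k(\sigma)e^{ik\theta}$ on $\mathcal A$ with continuous coefficients and $\sum\|h_k\|<\infty$. Let $W^n$ consist of the functions whose derivatives of order at most $n$ lie in $W$, and let $W_J\subset W$ consist of those vanishing for $\sigma\notin J$. By \eqref{modes} the formulas above define a bounded operator $\mathcal S:W_J\to W^2\times W^1$ with $\mathcal L\mathcal S=I$. It commutes with rotations, and $\mathcal Sh$ vanishes for $\sigma\notin J$.

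\emph{Step 3: the nonlinear equation.} The map $\mathcal F:W^2\times W^1\to W$ is smooth. For $Z\in W^2\times W^1$ and $r,h\in W_J$ consider the following equation in $W_J$:
\[
r+\mathcal F(Z+\mathcal Sh)-\mathcal F(Z)=0 .
\]
It holds at $(Z,r,h)=(Z_\infty,0,0)$, where the derivative in $h$ is the identity. The implicit function theorem gives a smooth solution map $h=H(Z,r)$ near this point. By uniqueness $H$ commutes with rotations.

Let $\vartheta(\sigma)$ be smooth, zero to the left of $J$ and one to the right of $J$. Put $\tilde Z_L=Z_\infty+\vartheta(Z_L-Z_\infty)$. Then $r_L=\mathcal F(\tilde Z_L)$ lies in $W_J$ and tends to zero in $C^\infty$. With $h_L=H(\tilde Z_L,r_L)$, the pair $(\xi,y)=\tilde Z_L+\mathcal Sh_L$ solves \eqref{F} and has the required values on both sides of $J$.

\emph{Step 4: smoothness.} The rotations of $(\tilde Z_L,r_L)$ form a smooth curve in $W^2\times W^1\times W_J$, and all derivatives of this curve tend to zero as $L\to\infty$. Apply $H$ and the chain rule. For every $n\ge0$ we find that $\partial_\theta^nh_L$ belongs to $W$ and tends to zero there. By \eqref{modes}, $\xi$ is smooth and tends to $\xi_\infty$ in $C^\infty$, while $\partial_\theta^n(y-y_\infty)\to0$ in $C^1$ for every $n$. In particular $\xi'\ne0$ for large $L$. So \eqref{F} expresses $y'$ as a smooth function of $\sigma$, $y$, $y_\theta$ and derivatives of $\xi$. Induction on the number of $\sigma$ derivatives shows that $y$ is smooth and tends to $y_\infty$ in $C^\infty$. Consequently $\beta=P^{-2}\partial\db\chi$ tends uniformly to $\epsilon$, and it lies in $(0,\frac12)$ for large $L$.
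\end{proof}

\section{Derivation of the flat band}\label{sec-index}

We now prove Theorem \ref{main}. Fix a large $L$. Theorems \ref{matrix}, \ref{incl} and \ref{glue} together give a compatible set on $\mathbb T_L\setminus\Sigma$, where $\Sigma=\{0,z_1,\dots,z_N\}$. Its medium is smooth and satisfies \eqref{pos} on all of $\mathbb T_L$. We extend everything periodically to the plane.

Call a smooth function $f$ on the complement of the translates of $\Sigma$ \emph{admissible} if $f/\bar z$ is smooth near $0$ and $Ef$ is smooth near each $z_i$, and if the same holds for every lattice translate of $f$. We first determine when an admissible solution of \eqref{CR} gives a displacement that is smooth across $\Sigma$.

Near the origin put $f=\bar zF$. Equation \eqref{CR} and the formula for $v$ become
\begin{equation}\label{at0}
\db F+\frac{1+\beta\tau}{\bar z}F=\frac{(s-\ell)z}{\bar z^2}\bar F,\qquad
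v=\bar z\,\partial F+\frac{(c+\beta\tau)\bar z}{z}F+\ell\bar F .
\end{equation}
All the coefficients are smooth, by property 2 of Theorem \ref{incl}. So $v$ is smooth at the origin with no further condition.

Near $z_i$ put $f=F/E$. Using \eqref{ansatz} we obtain
\begin{equation}\label{atzi}
(\db+a)F=e^{-\phi}q\bar F,\qquad
v=\frac{\partial F+(\partial\phi-\bar a)F}{E}+\overline{(j/E)}\,\bar F,\qquad w=tv-\delta Ee^\phi\bar F .
\end{equation}
The equation for $F$ again has smooth coefficients. The functions $v$ and $w$ are bounded near $z_i$ provided that
\begin{equation}\label{constraint}
\big(\partial F+(\partial\phi-\bar a)F\big)(z_i)=0 .
\end{equation}
A bounded solution of \eqref{sys} on a punctured disk is a distributional solution on the whole disk, since cutting off at radius $r$ produces an error $O(r)$. It is then smooth by elliptic regularity.

Thus, by Lemmas \ref{first} and \ref{rep}, every admissible solution $f$ of \eqref{CR} that satisfies \eqref{constraint} at all translates of the $z_i$ gives a smooth real solution $u[f]$ of \eqref{lame} on $\mathbb R^2$. The map $f\mapsto u[f]$ is real linear and commutes with lattice translations. It is injective, because $u$ determines $v$ and $w$, and hence $P\bar f=tv-w$.

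Now fix $\alpha\in Y^*$. Consider pairs $(f,g)$, with $f$ and $\bar g$ admissible, that are multiplied by $e^{i\alpha\cdot n}$ under translation by $Ln$ and satisfy
\begin{equation}\label{pair}
(\db+a)f=bg,\qquad(\partial+\bar a)g=\bar bf .
\end{equation}
The admissible quasi-periodic functions are the smooth sections of a complex line bundle over $\mathbb T_L$, with local frames $\bar z$ near $0$ and $1/E$ near $z_i$. Each frame $1/E$ has a simple pole and contributes one to the degree. The frame $\bar z=|z|^2/z$ has the same winding number as a simple pole, and it also contributes one. The constant Bloch multipliers do not affect the degree, which is therefore $N+1$.

By \eqref{at0} and \eqref{atzi}, $\db+a$ is a Cauchy--Riemann operator with smooth coefficients on this bundle. The Riemann--Roch theorem states that such an operator on a torus is Fredholm from $H^1$ to $L^2$, with complex index equal to the degree, see \cite[Appendix C]{MS}. The operator $\partial+\bar a$ in \eqref{pair} is the complex conjugate of the same operator at quasi-momentum $-\alpha$, so its index is also $N+1$. In the local frames the coupling terms in \eqref{pair} are multiplications by smooth functions, and so they are compact from $H^1$ to $L^2$. Hence the complex linear system \eqref{pair} has index $2N+2$. Its solutions are smooth sections and form a space of dimension at least $2N+2$.

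Impose \eqref{constraint} on $f$ and on $\bar g$ at $z_1,\dots,z_N$. These are $2N$ complex linear conditions on $(f,g)$, and by quasi-periodicity they then hold at all translates. A space of dimension at least two remains. For $(f,g)$ in this space the functions
\[
f_1=\frac{f+\bar g}{2},\qquad f_2=\frac{f-\bar g}{2i}
\]
are admissible solutions of \eqref{CR} satisfying \eqref{constraint}. The map $(f,g)\mapsto u[f_1]+iu[f_2]$ is complex linear and injective, and it commutes with lattice translations. Its values are therefore quasi-periodic solutions of \eqref{lame} with multipliers $e^{i\alpha\cdot n}$. The crystal with coefficients $\lambda(Lx)$, $\mu(Lx)$ and $L^2\omega^{-2}\rho(Lx)$ has period one and satisfies property 1. Its moduli are constant outside $N+1$ disks of radius $O(1/L)$, with $N$ independent of $L$. This is property 3.

For property 2 choose $\alpha_0$ at which $\dim\ker(A^\alpha-\omega^2)$ is smallest. For $\alpha$ near $\alpha_0$, the spectral projection of $A^\alpha$ for a small interval about $\omega^2$ has constant rank and is analytic in $\alpha$, see \cite{Kato}. By minimality its range is $\ker(A^\alpha-\omega^2)$. We obtain Bloch waves $u_\alpha(x)$ of frequency $\omega$ that are smooth in $(\alpha,x)$. For every smooth $\psi$ supported near $\alpha_0$ the field $\int\psi(\alpha)u_\alpha\,d\alpha$ solves \eqref{lame}. Integration by parts in $\alpha$ shows that it belongs to the Schwartz class, and by the Floquet transform it vanishes only if $\psi=0$. This completes the proof of Theorem \ref{main}. \qed

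\section{Derivation of the criterion for absolute continuity}\label{sec-ac}

We prove Theorem \ref{ac} by the method of Thomas \cite{Tho}. The operator $\mathcal D$ plays the part of the matrix transport operator in the work of Eskin and Ralston \cite{ER} on the elastic inverse problem. The failure of regularity is analogous to the magic angle condition of \cite{BEWZ}.

It suffices to exclude eigenvalues. Suppose that $\omega^2$ is an eigenvalue of $A$. For every $\alpha\in\mathbb C^2$ there is then a nonzero $\alpha$ quasi-periodic solution $u$ of \eqref{lame}. Let $\Psi_1$ and $\Psi_2$ be the pairs $(v,w)$ that Lemma \ref{first} attaches to its real and imaginary parts. The fields
\[
\phi_+=e^{-i\alpha\cdot x}(\Psi_1+i\Psi_2),\qquad\phi_-=e^{-i\alpha\cdot x}(\bar\Psi_1+i\bar\Psi_2)
\]
are periodic and not both zero. They satisfy
\[
(\mathcal D+k)\phi_+=B\phi_-,\qquad(\bar{\mathcal D}+l)\phi_-=\bar B\phi_+ ,
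\]
where $k=\frac i2(\alpha_1+i\alpha_2)$ and $l=\frac i2(\alpha_1-i\alpha_2)$ can be prescribed independently. Choose $k$ so that $\mathcal D+k$ is invertible, and take $l=\bar k+\pi in$ with $n\in\mathbb N$. Then
\[
(\bar{\mathcal D}+l)^{-1}=e^{-2\pi inx_1}(\bar{\mathcal D}+\bar k)^{-1}e^{2\pi inx_1}.
\]
This tends strongly to zero in $L^2$ as $n\to\infty$, since the middle factor is compact and the right factor tends weakly to zero. The operator $\bar B(\mathcal D+k)^{-1}B$ is compact, so $(\bar{\mathcal D}+l)^{-1}\bar B(\mathcal D+k)^{-1}B$ tends to zero in norm. But this last operator fixes $\phi_-$. For large $n$ we conclude that $\phi_-=0$ and then $\phi_+=0$, a contradiction.

Regularity is an open condition because $\mathcal D$ depends continuously on $(\lambda,\mu)\in C^1$. The operator $\db+1$ is invertible on periodic functions. If $\mu$ is constant, then $\mathcal D+1$ is triangular with this operator on the diagonal, so the moduli are regular. For general moduli keep $\mu$ and replace $\beta$ by $\zeta\beta$, with $\zeta\in\mathbb C$. At $\zeta=0$ the operator $\mathcal D+1$ is diagonal with entries $\mu^{\mp1/2}(\db+1)\mu^{\pm1/2}$, so it is invertible. By the analytic Fredholm theorem it is invertible for all but finitely many $\zeta\in(0,1]$. These values of $\zeta$ give regular moduli with $\kappa>0$, which tend to $(\lambda,\mu)$ in $C^\infty$ as $\zeta\to1$. \qed

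\appendix
\section{Appendix: Proof of Lemma \ref{pot}}

Up to an additive constant $\mathcal G_L(z)$ is the Green's function of the unit torus evaluated at $z/L$. Hence
\begin{equation}\label{green}
|\nabla^n\mathcal G_L(z)|\le M\operatorname{dist}(z,0)^{-n},\qquad n=1,2,
\end{equation}
where the distance is taken on $\mathbb T_L$. The same bounds hold for $L=\infty$. The function $F_0=F-\varphi_0\int F$ has integral zero and satisfies $|F_0|\le M\langle z\rangle^{-4}$. By \eqref{green}, $\nabla\mathcal K_LF=\nabla\mathcal G_L*F_0$ is bounded. For $|z|\ge1$ write
\[
\nabla\mathcal K_LF(z)=\int\big(\nabla\mathcal G_L(z-y)-\nabla\mathcal G_L(z)\big)F_0(y)\,dy .
\]
On $|y|\le|z|/2$ the difference of the kernels is at most $M|y|/|z|^2$, so this region contributes at most $M|z|^{-2}$. On $|y|>|z|/2$ we bound the two kernels separately, and we split the region according to whether $\operatorname{dist}(y,z)\le|z|$. Each part contributes at most $M|z|^{-3}$. This proves the gradient bound. Since $\mathcal K_LF(0)=0$, integration along the segment from $0$ to $z$ bounds $\mathcal K_LF$ itself. \qed

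\end{document}
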